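\documentclass[a4paper,12pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}\newcommand{\cM}{\mathcal M}\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}\newcommand{\cV}{\mathcal V}\newcommand{\cU}{\mathcal U}
\newcommand{\p}{\mathfrak p}\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\res}{res}\DeclareMathOperator{\Span}{Span}

\title{On the linear independence of values of\\ Katz's two-variable $p$-adic $L$-function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E$ be an elliptic curve with complex multiplication and $p\geqslant5$ a prime of good ordinary reduction. The Eisenstein--Kronecker numbers of $E$ have $p$-adic limits $e_{-a,b}$, for $a\geqslant1$, $b\geqslant0$, $(a,b)\neq(1,0)$. In class number one, these are the normalized non-critical values of Katz's two-variable $p$-adic $L$-function. We prove that $1$ and the $e_{-a,b}$ with $a\leqslant A$, $b<B$ span a space of dimension $\gg\sqrt{AB/\log(AB)}$ over any number field, whatever the shape of the rectangle. We also obtain arbitrarily many independent values in regions where $a$ and $b$ are large and comparable. The proof rests on a Hankel matrix of $p$-adic integrals on $E$ and on a Wronskian estimate.
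\end{abstract}

\section{Introduction}

Let $E:y^2=4x^3-g_2x-g_3$ be an elliptic curve with algebraic coefficients and complex multiplication, and let $\Gamma\subset\C$ be its period lattice. The \emph{Eisenstein--Kronecker numbers} of $E$ are defined for integers $k,b\geqslant0$, by analytic continuation in $s$, as
\[
e_{k,b}=(-1)^{k+b}\,k!\left(\frac{\pi}{\mathrm{covol}(\Gamma)}\right)^{b}
\sum_{\gamma\in\Gamma\setminus\{0\}}\frac{\overline\gamma^{\,b}}{\gamma^{k+1}|\gamma|^{2s}}\Bigg|_{s=0}.
\]
By a theorem of Damerell they are algebraic. They are to the Hecke $L$-functions of an imaginary quadratic field what the Bernoulli numbers are to the Riemann zeta function.

Fix a prime $p\geqslant5$ and an embedding $\overline\Q\subset\C_p$ for which the equation of $E$ has good ordinary reduction. For $a\geqslant1$ and $b\geqslant0$ with $(a,b)\ne(1,0)$, the limit
\[
e_{-a,b}=\lim_{\nu\to\infty}e_{\nu!-a,\,b}
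\]
exists in $\C_p$ (see Proposition~\ref{prop:integral}). This is the limiting process which produces the $p$-adic zeta values from the Bernoulli numbers.

Suppose for instance that $\mathrm{End}(E)$ is a maximal order of class number one, with $w_0$ units. Then $e_{-a,b}=0$ unless $w_0$ divides $b-a+1$. In the latter case, the interpolation formula of \cite{Katz,deShalit} identifies $e_{-a,b}$ with the value of Katz's $p$-adic $L$-function attached to the unramified Hecke character $(\alpha)\mapsto\alpha^{a-1}\overline\alpha^{\,b}$, up to a nonzero algebraic factor and the usual power of the $p$-adic period. These characters are non-critical, and the excluded pair $(1,0)$ corresponds to the pole. Bannai, Kobayashi and Tsuji \cite{BKT} showed that such values are specializations of the $p$-adic elliptic polylogarithm.

The problem we study is to find how many of these numbers are linearly independent, and where in the quadrant they lie. Given a number field $L$ and integers $A,B\geqslant1$, $a_0,b_0\geqslant0$, we put
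\[
\cV=L+\Span_L\big(e_{-a,b}\;:\;a_0<a\leqslant A,\;\; b_0\leqslant b<B,\;\;(a,b)\ne(1,0)\big)\subset\C_p .
\]

\begin{theorem}\label{th:main}
There is a constant $c>0$, depending only on $E$ and on the embedding $\overline\Q\subset\C_p$, such that whenever $AB\geqslant2$,
\[
\dim_L\cV\;\geqslant\;c\,\min\left(\sqrt{\frac{AB}{[L:\Q]\log(AB)}},\;\frac A{a_0},\;\frac B{b_0}\right).
\]
A fraction with denominator $0$ is to be read as $+\infty$.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $L$ be a number field.
\begin{enumerate}
\item[\textbf{a)}] For $S$ large, the $e_{-a,b}$ with $a,b\leqslant S$ span an $L$-vector space of dimension $\gg S/\sqrt{\log S}$.
\item[\textbf{b)}] For $S$ large, each of the two families $(e_{-a,0})_{2\leqslant a\leqslant S}$ and $(e_{-1,b})_{1\leqslant b\leqslant S}$ spans an $L$-vector space of dimension $\gg\sqrt{S/\log S}$.
\item[\textbf{c)}] For every $r\geqslant 1$ there is $\varepsilon>0$, independent of $L$, such that for all large $S$ at least $r$ of the $e_{-a,b}$ with $\varepsilon S\leqslant a,b\leqslant S$ are linearly independent over $L$.
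\end{enumerate}
\end{corollary}

Lower bounds of this kind begin with Rivoal and Ball--Rivoal \cite{BR}, who showed that the odd zeta values up to $\zeta(S)$ span a space of dimension $\gg\log S$. Fischler and Rivoal \cite{FR} extended that bound to the iterated primitives of a $G$-function, and Fischler \cite{Fischler} improved it to $\sqrt{S/\log S}$ for zeta values and polylogarithms. On the $p$-adic side, after the irrationality theorems of Calegari \cite{Calegari} and Beukers \cite{Beukers}, Sprang \cite{Sprang} obtained a logarithmic bound for the Kubota--Leopoldt $L$-functions. His theorem is the closest one to ours. We know of no published bound of this type for the $p$-adic $L$-functions of elliptic curves. The results announced by OpenAI in December 2026 on complex periods and on $p$-adic exponentials and logarithms do not, as far as we know, apply to the $e_{-a,b}$, and we do not use them. Theorem~\ref{th:main} says nothing about an individual value, and our method does not isolate a cyclotomic line $a-b=\mathrm{constant}$.

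In Section~\ref{sec:proof} we express the $e_{-a,b}$ as integrals on the formal group of $E$, in the spirit of \cite{BKT}, and we form a Hankel matrix of such integrals. This matrix is $p$-adically close to a matrix of small rank. After replacing the $e_{-a,b}$ by simultaneous algebraic approximations, we apply the product formula to a maximal minor. The values that we wish to leave out contribute only a matrix of small rank, so they need not be approximated. Two estimates are required: one on denominators, proved in Section~\ref{sec:size}, and one on the rank, proved in Section~\ref{sec:rank}. Section~\ref{sec:examples} contains examples.

Several ideas are borrowed. The estimate of the minor is that of Laurent's interpolation determinants \cite{Laurent}. For Hankel determinants in irrationality proofs we refer to \cite{Zudilin,FLSZ}, and dimension bounds are tied to simultaneous approximation in \cite{CM}. The factor $\log(AB)$ comes from the small least common multiple of products of distinct integers, as in \cite{Fischler}. The rank estimate is a Wronskian argument of the type used by Shidlovskii, Chudnovsky and Bertrand--Beukers \cite{BB}.

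\section{Proof of the main result}\label{sec:proof}

\subsection{An integral formula for the $e_{-a,b}$}

Let $\sigma$ be the Weierstrass sigma function of $\Gamma$. We set
\[
s_2=-e_{1,0},\qquad\theta(z)=e^{-s_2z^2/2}\sigma(z),\qquad \partial=\frac{\dd}{\dd z},\qquad\zeta=\frac{\partial\theta}{\theta},
\]
so that $\partial\zeta=-x-s_2$. We expand all functions in the local parameter $t=-2x/y$ at the origin $O$ of $E$. Thus $z$ becomes the formal logarithm, and $\omega=\dd x/y=\dd z$. The symbol $\Res$ denotes the residue at $t=0$. We normalize $|p|=1/p$ and write $\mathfrak o$ for the ring of integers of $\C_p$.

We use three known facts. The first two are in \cite{BK}, and the third is the classical description of formal groups of height one (see \cite{deShalit}).
\begin{enumerate}
\item[(i)] We have
\[
\Theta(z,w):=\frac{\theta(z+w)}{\theta(z)\theta(w)}=\frac1z+\frac1w+\sum_{k,b\geqslant0}e_{k,b}\frac{z^k}{k!}\frac{w^b}{b!}.
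\]
\item[(ii)] We have $\theta\in t\,\mathfrak o[[t]]^\times$. In particular $\zeta\in t^{-1}\mathfrak o[[t]]$.
\item[(iii)] The formal group of $E$ is isomorphic over $\mathfrak o$ to the formal multiplicative group, by a series $T\in t\,\mathfrak o[[t]]^\times$ such that $\log(1+T)=\Omega_pz$ with $\Omega_p\in\mathfrak o^\times$.
\end{enumerate}

Let $C$ be the group of $p$-torsion points of the formal group, and $C^*=C\setminus\{O\}$. By (iii), $C$ has order $p$, and every $Q\in C^*$ satisfies
\[
|t(Q)|=\rho:=p^{-1/(p-1)},\qquad z(Q)=0.
\]
We fix a number field $K$ containing $g_2,g_3,s_2$ and the coordinates of these points. The value $\zeta_Q$ of the series $\zeta$ at $t(Q)$ lies in $K$. Indeed, $\zeta((p+1)z)-(p+1)\zeta(z)$ belongs to $K(E)$ and takes the value $-p\zeta_Q$ at $Q$.

Replacing $L$ by $LK$ does not increase $\dim_L\cV$ and multiplies $[L:\Q]$ by at most $[K:\Q]$. \emph{We may therefore assume that $K\subset L$.}

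For a Laurent series $f$ converging on $0<|t|<1$, write $f\omega=\sum_kf_kt^{k-1}\dd t$ and put
\[
I(f)=\sum_{Q\in C^*}\;\sum_{k\ne0}\frac{f_k}{k}\,t(Q)^k .
\]
If $f$ has no pole, $I(f)$ is the sum of the integrals of $f\omega$ from $O$ to the points of $C^*$. Define $F_b$ by
\[
\Theta(z,w)=\frac1w+\sum_{b\geqslant0}F_b(z)\frac{w^b}{b!}.
\]
Let $\cO=L[x,y]$ be the ring of functions on $E$ which are regular outside $O$. Taylor's formula for $\log\theta(z+w)$ gives $\Theta=e^{w\zeta}\,\Xi$ with $w\,\Xi\in1+w^2\cO[[w]]$. Hence $F_0=\zeta$ and $F_b\in\cO[\zeta]$.

\begin{proposition}\label{prop:integral}
Let $a,b\geqslant0$ with $(a,b)\ne(0,0)$. Then the limit $e_{-a-1,b}$ exists, and
\[
e_{-a-1,b}=\frac{(-1)^{a+1}}{p\,a!}\,I(z^aF_b).
\]
\end{proposition}

\begin{proof}
We first show that every power series $f$ in $t$ with bounded coefficients satisfies
\begin{equation}\label{eq:limit}
\lim_{\nu\to\infty}(\partial^{\nu!-a-1}f)(0)=\frac{(-1)^{a+1}}{p\,a!}\,I(z^af).
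\end{equation}
By (iii), $f=\int_{\Z_p}(1+T)^u\,\dd\mu(u)$ for a bounded measure $\mu$, and $(\partial^kf)(0)=\Omega_p^k\int u^k\,\dd\mu(u)$. The limit in \eqref{eq:limit} therefore exists and equals $g(0)$, where
\[
g=\Omega_p^{-a-1}\int_{\Z_p^\times}u^{-a-1}(1+T)^u\,\dd\mu(u).
\]
For a function $F$ analytic on $|t|<1$, let $\mathrm{Av}\,F$ be the average of its translates by the $p$ points of $C$. Then $\partial^{a+1}g=f-\mathrm{Av}f$ and $\mathrm{Av}\,g=0$. Consider
\[
F=\frac1{a!}\sum_{j=0}^a(-1)^j\binom aj z^{a-j}\int_0^t z^jf\omega ,
\]
which satisfies $\partial^{a+1}F=f$ and $F(0)=0$. The function $g-F+\mathrm{Av}F$ is killed by $\partial^{a+1}$, so it is a polynomial in $z$, and is thus invariant under $C$. Since its average is zero, it vanishes. Hence $g(0)=-\frac1p\sum_{Q\in C^*}F(Q)$, and \eqref{eq:limit} follows from $z(Q)=0$.

For $b\geqslant1$, facts (i) and (ii) show that $F_b$ is a bounded power series with $(\partial^kF_b)(0)=e_{k,b}$, and \eqref{eq:limit} is the assertion. For $b=0$ and $a\geqslant1$, we take $f=\zeta(z)-2\zeta(2z)$, which is also a bounded power series. We have $(\partial^kf)(0)=(1-2^{k+1})e_{k,0}$. Moreover $I(z^af)=(1-2^{-a})I(z^a\zeta)$, because multiplication by $2$ permutes $C^*$. We conclude by dividing \eqref{eq:limit} by $1-2^{-a}$.
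\end{proof}

We now replace $z$ and $\zeta$ by indeterminates. Let $\cM=\cO[X,Y]$, with $\partial X=1$ and $\partial Y=-x-s_2$. The substitution $f\mapsto\hat f=f(z,\zeta)\in L((t))$ commutes with $\partial$, and we write $I(f)$ for $I(\hat f)$. By definition of $I$,
\begin{equation}\label{eq:tau}
I(\partial f)=\tau(f):=\sum_{Q\in C^*}f(0,\zeta_Q)(Q)-(p-1)\Res\Big(\hat f\,\frac{\dd t}t\Big)\in L .
\end{equation}
Let $\cP(A,B)\subset L[X,Y]$ be the space of polynomials with $\deg_X<A$ and $\deg_Y<B$. The module $\cM(A,B)=\cO\otimes\cP(A,B)$ is stable under $\partial$. Define $\Phi_b\in\cM$ by $e^{wY}\Xi=1/w+\sum_b\Phi_bw^b/b!$, so that $\hat\Phi_b=F_b$. Finally, for $f\in\cM$, put
\[
\res(f)=\Res\big(f(z+U,\zeta+V)\,\omega\big)\in L[U,V].
\]

\begin{lemma}\label{lem:reduction}
\textbf{a)} We have $\cM(A,B)\subset\partial\cM+\Span_L(X^a\Phi_b:a<A,\ b<B)$.

\textbf{b)} We have $\res\circ\,\partial=0$ and $\res(X^a\Phi_b)=U^aV^b$.
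\end{lemma}

\begin{proof}
\textbf{a)} Put $\cN_b=\partial\cM+\cP(A,b+1)$. Since $\cO=\partial\cO+L+Lx$, integration by parts and induction on the degree in $X,Y$ give
\[
\cM(A,b)\subset\partial\cM+\cP(A,b)+x\cP(A,b).
\]
The identity $\partial(X^aY^{j+1})=aX^{a-1}Y^{j+1}-(j+1)(x+s_2)X^aY^j$ then shows that $\cM(A,b)\subset\cN_b$.

From $w\,\Xi\in1+w^2\cO[[w]]$ we get $X^a\Phi_b\in X^aY^{b+1}/(b+1)+\cM(A,b)$ for $a<A$. Thus $\cN_{b+1}\subset\cN_b+\Span_L(X^a\Phi_b:a<A)$. As $\cN_0=\partial\cM$, the result follows by induction.

\textbf{b)} An exact differential has no residue, which proves the first identity. The substitution $Y=\zeta+V$ turns $e^{wY}\Xi$ into $e^{wV}\Theta(z,w)$, whose polar part in $z$ is $e^{wV}/z$ by (i). This proves the second.
\end{proof}

\subsection{Study of an auxiliary matrix}

We first remove the values which are not among the generators of $\cV$. Call a pair $(a,b)$ with $0\leqslant a<A$, $0\leqslant b<B$ \emph{discarded} if $a<a_0$, or $b<b_0$, or $(a,b)=(0,0)$. Let $\lambda:L[U,V]\to\C_p$ be the linear map sending $U^aV^b$ to $I(X^a\Phi_b)$ if $(a,b)$ is discarded, and every other monomial to $0$. We put
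\[
I'=I-\lambda\circ\res .
\]
By \eqref{eq:tau}, Proposition~\ref{prop:integral} and Lemma~\ref{lem:reduction},
\begin{equation}\label{eq:Iprime}
I'\circ\partial=\tau\qquad\text{and}\qquad I'\big(\cM(A,B)\big)\subset\cV .
\end{equation}

Set
\[
\alpha=\lceil A/2\rceil,\qquad\beta=\lceil B/2\rceil,\qquad m=\alpha\beta,\qquad h=a_0\beta+b_0\alpha+1 .
\]
If $m=1$, then $AB\leqslant4$ and Theorem~\ref{th:main} is trivial. We assume that $m\geqslant2$. \emph{From now on $L,A,B,a_0,b_0$ are fixed and $n$ tends to infinity. The constants $c_1,c_2$ depend only on $E$ and the $p$-adic embedding.}

Let $\cO_n\subset\cO$ be the space of functions with a pole of order at most $n$. It has dimension $n$, with basis the $x^iy^j$ such that $j\leqslant1$ and $2i+3j\leqslant n$. For a linear form $J$ on $\cM(A,B)$, let $M_n(J)$ be the matrix, in the monomial bases, of the bilinear form
\[
(R,R')\longmapsto J(RR'),\qquad R\in\cO_n\otimes\cP(\alpha,\beta),\quad R'\in\cO_{4n}\otimes\cP(\alpha,\beta).
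\]
It has $N=mn$ rows and $4N$ columns.

\begin{lemma}\label{lem:lowrank}
For $n$ large and every integer $\ell\geqslant10n$, we can write $M_n(I')=M'+M''$, where $M'$ has rank at most $\ell+8hn$ and the entries of $M''$ have absolute value at most $\rho^{\ell/3}$.
\end{lemma}

\begin{proof}
The series $x,y,\zeta$ and $\omega/\dd t$ have coefficients in $\mathfrak o$, and the coefficient of $t^k$ in $z^a$ has absolute value at most $k^a$. Let $R,R'$ be basis monomials. Then $\hat R$ and $\hat R'$ have poles of order at most $n+\beta$ and $4n+\beta$. Split $\hat R=R_1+R_2$, where $R_1$ consists of the terms of degree less than $\ell$ in $t$.

The $R_1$ lie in a space of dimension at most $\ell+2n$, which bounds the rank of the matrix $\big(I(R_1\hat R')\big)$. On the other hand, for $n$ large,
\[
|I(R_2\hat R')|\leqslant\max_{k\geqslant\ell-5n}(k+6n)^{2\alpha+1}\rho^k\leqslant\rho^{\ell/3},
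\]
because $\ell-5n\geqslant\ell/2\geqslant5n$.

It remains to show that $M_n(\lambda\circ\res)$ has rank at most $6hn$. Consider the form $(P,P')\mapsto\lambda(PP')$ on polynomials with $\deg_U<\alpha$ and $\deg_V<\beta$. It vanishes when $P=U^aV^b$ with $a\geqslant a_0$, $b\geqslant b_0$ and $(a,b)\ne(0,0)$. Its rank is thus at most $h$, and we can write it as $\sum_{i\leqslant h}\lambda_i(P)\lambda'_i(P')$. Consequently
\[
\lambda(\res(RR'))=\sum_{i\leqslant h}\Res\Big(\lambda_i\big(R(z+U,\zeta+V)\big)\,\lambda'_i\big(R'(z+U,\zeta+V)\big)\,\omega\Big).
\]
Each term factors through the residue pairing between Laurent series with poles of order at most $n+\beta$ and $4n+\beta$. That pairing has rank at most $5n+2\beta\leqslant6n$.
\end{proof}

\begin{definition}
A linear form $J:\cM(A,B)\to L$ is \emph{admissible}, with constant $\kappa\in L$, if $J(\partial f)=\kappa\,\tau(f)$ for all $f\in\cM(A,B)$.
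\end{definition}

The next two propositions are proved in Sections~\ref{sec:size} and~\ref{sec:rank}. The \emph{house} of an algebraic number is the largest modulus of its conjugates.

\begin{proposition}\label{prop:size}
Let $J_1,\dots,J_d$ be fixed admissible forms. For $n$ large there is an integer $D\geqslant1$ such that the entries of all the matrices $D\,M_n(J_i)$ are algebraic integers of house at most $\exp(c_1n\log m)$.
\end{proposition}

\begin{proposition}\label{prop:rank}
If $n>(3m+1)B+2pm^2$, then $M_n(J)$ has rank $N$ for every admissible form $J$ whose constant is not zero.
\end{proposition}

It matters that the threshold in Proposition~\ref{prop:rank} is independent of $J$, since our form $J$ will vary with $n$.

\subsection{Proof of Theorem~\ref{th:main}}

Let $\p$ be the prime of $L$ defined by the embedding, $\mathrm N\p$ its norm, and $\delta=[L:\Q]$. The space $\cV$ is contained in the completion $L_\p$. Let $d=\dim_L\cV$, and choose a basis $\xi_1=1,\xi_2,\dots,\xi_d$ of $\cV$ with $|\xi_i|\leqslant1$. By \eqref{eq:Iprime}, we have on $\cM(A,B)$
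\[
I'=\xi_1J_1+\dots+\xi_dJ_d,
\]
where $J_1$ is admissible with constant $1$ and the other $J_i$ are admissible with constant $0$.

Put $c_2=3/\log(1/\rho)$. Let $k$ be the largest integer such that
\[
\Lambda:=k\log\mathrm N\p\leqslant\frac{N}{4c_2d}.
\]
The pigeonhole principle provides integers $y_1,\dots,y_d$ of $L$, not all zero, of house $O\big(e^{\Lambda(1-1/d)/\delta}\big)$, such that
\[
y_i\equiv y_1\xi_i\pmod{\p^k}\qquad(2\leqslant i\leqslant d).
\]
If $y_1$ were zero, some nonzero $y_i$ would lie in $\p^k$ and have norm at least $e^\Lambda$. This is impossible for $n$ large. Hence $J=\sum y_iJ_i$ is admissible with constant $y_1\ne0$.

By Propositions~\ref{prop:size} and~\ref{prop:rank}, the matrix $D\,M_n(J)$ has a nonzero minor $\Delta$ of order $N$. It is an algebraic integer, and for $n$ large
\begin{equation}\label{eq:upper}
\log\big|\mathrm N_{L/\Q}\Delta\big|_\infty\leqslant N\Lambda\Big(1-\frac1d\Big)+2c_1\delta Nn\log m .
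\end{equation}

We next bound $\Delta$ at $\p$. Apply Lemma~\ref{lem:lowrank} with $\ell=\lceil c_2\Lambda\rceil+10n$, and write
\[
D\,M_n(J)=y_1DM'+\Big(y_1DM''+\sum_i(y_i-y_1\xi_i)\,D\,M_n(J_i)\Big).
\]
The entries of the matrix in parentheses have absolute value at most $\epsilon=e^{-\Lambda/[L_\p:\Q_p]}$, which is the absolute value of a local generator of $\p^k$. It follows that $y_1DM'$ has entries in $\mathfrak o$. Its rank is at most
\[
r=c_2\Lambda+19hn.
\]
Expanding $\Delta$ by multilinearity gives $|\Delta|\leqslant\epsilon^{N-r}$, so the left-hand side of \eqref{eq:upper} is at least $(N-r)\Lambda$. Therefore
\begin{equation}\label{eq:final}
\Lambda\Big(\frac Nd-r\Big)\leqslant2c_1\delta Nn\log m .
\end{equation}

If $d\leqslant m/(38h)$, then $r\leqslant3N/(4d)$. Since $\Lambda/n$ tends to $m/(4c_2d)$, inequality \eqref{eq:final} yields
\[
m\leqslant32\,c_1c_2\,\delta\,d^2\log m .
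\]
Otherwise,
\[
d>\frac m{38h}\geqslant\frac1{114}\min\Big(\frac\alpha{a_0},\frac\beta{b_0},m\Big).
\]
As $\alpha\geqslant A/2$, $\beta\geqslant B/2$ and $AB/4\leqslant m\leqslant AB$, the theorem holds in both cases. \qed

\section{The differential system of an admissible form}\label{sec:size}

In this section we represent an admissible form by residues against a solution of a triangular differential system. We then estimate the denominators of that solution.

\subsection{Construction of the system}

\begin{lemma}\label{lem:duality}
\textbf{a)} Every linear form on $\cO$ can be written $f\mapsto\Res(fg\omega)$ with $g\in t^{-1}L[[t]]$.

\textbf{b)} Let $g\in L((t))$ and $k\geqslant1$. If $\Res(fg\omega)=0$ for all $f\in\cO_k$, then $g=P+O(t^k)$ for some $P\in\cO$. If this holds for all $f\in\cO$, then $g\in\cO$.
\end{lemma}

\begin{proof}
The basis monomials of $\cO$ have poles of order $0,2,3,\dots$. Their residue pairing with $t^{-1},t,t^2,\dots$ is therefore triangular with nonzero diagonal, which proves \textbf{a)}.

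For \textbf{b)}, choose $P\in\cO$ such that $g-P$ involves only $t^{-1},t,t^2,\dots$. By the residue theorem, $\Res(fP\omega)=0$ for all $f\in\cO$. The same triangularity now gives the result.
\end{proof}

For $Q\in C^*$, the function $g_Q=\dfrac{y+y(Q)}{2(x-x(Q))}$ has simple poles at $O$ and $Q$ and no other pole, and $g_Q\omega$ has residue $1$ at $Q$. Thus $f(Q)=-\Res(fg_Q\omega)$ for $f\in\cO$.

\begin{lemma}\label{lem:system}
Let $J$ be admissible with constant $\kappa$. There are $\cO$-linear maps $H:\cM(A,B)\to L((t))$ and $S_0:\cM(A,B)\to\cO$ such that $H(\cP(A,B))\subset t^{-1}L[[t]]$ and, for all $f\in\cM(A,B)$,
\begin{gather}
J(f)=\Res\big(H(f)\,\omega\big),\label{eq:JH}\\
\partial H(f)-H(\partial f)=S(f)+\kappa(p-1)\frac{\partial t}{t}\hat f,\label{eq:system}
\end{gather}
where $S(f)=S_0(f)+\kappa\sum_{Q\in C^*}g_Q\,f(0,\zeta_Q)$.
\end{lemma}

\begin{proof}
For each monomial $u\in\cP(A,B)$, Lemma~\ref{lem:duality}~\textbf{a)} gives a series $H(u)$ representing the form $f\mapsto J(fu)$ on $\cO$. This defines $H$ and proves \eqref{eq:JH}. For $f\in\cO$, integration by parts gives
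\[
J(\partial(fu))=-\Res\Big(f\,\big(\partial H(u)-H(\partial u)\big)\,\omega\Big),
\]
whereas \eqref{eq:tau} reads
\[
\tau(fu)=-\Res\Big(f\,\Big(\sum_{Q}g_Q\,u(0,\zeta_Q)+(p-1)\frac{\partial t}t\hat u\Big)\,\omega\Big).
\]
By admissibility and Lemma~\ref{lem:duality}~\textbf{b)}, equation \eqref{eq:system} holds for $u$ with some $S_0(u)\in\cO$. Both sides of \eqref{eq:system} are $\cO$-linear, so it holds in general.
\end{proof}

We extend $H$, $S$ and $f\mapsto\hat f$ linearly to $L((t))\otimes\cP(A,B)$, where \eqref{eq:system} remains valid. For $\varphi\in\cP(A,B)$, put
\[
\varphi^\natural=\varphi(z-X,\zeta-Y).
\]
Then $\partial\varphi^\natural=0$ and $\widehat{\varphi^\natural}=\varphi(0,0)$, so that
\begin{equation}\label{eq:horizontal}
\partial H(\varphi^\natural)=S(\varphi^\natural)+\kappa(p-1)\,\varphi(0,0)\frac{\partial t}t .
\end{equation}
Conversely, by the binomial formula, every monomial of $\cP(A,B)$ is a combination of the $\varphi^\natural$ with coefficients in $\Z[z,\zeta]$, of degree less than $A$ in $z$ and less than $B$ in $\zeta$.

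\subsection{Proof of Proposition~\ref{prop:size}}

Let $\delta_k$ be the least common multiple of all products of at most $A+B$ \emph{distinct} integers in $[1,k]$. The primes up to $\sqrt k$ contribute $e^{o(k)}$ to $\delta_k$, and a prime $l>\sqrt k$ occurs with exponent at most $\min(A+B,k/l)$. By the Prime Number Theorem,
\begin{equation}\label{eq:delta}
\log\delta_k\leqslant k\big(1+\log(A+B)\big)+o(k).
\end{equation}

Put $\zeta_1=\zeta-1/t$. Both $z$ and $\zeta_1$ are power series in $t$ without constant term, and their derivatives are algebraic over $K(t)$. By Eisenstein's theorem there is an integer $q\geqslant1$, depending only on $E$ and $C$, such that with $t=qv$ the series
\[
t^2x,\qquad t^3y,\qquad t\,g_Q,\qquad \frac{\dd z}{\dd v},\qquad\frac{\dd\zeta_1}{\dd v}
\]
are power series in $v$ with algebraic integer coefficients.

By the shuffle formula, $z^a\zeta_1^b$ is a sum of iterated integrals of length $j=a+b$ of the forms $\dd z$ and $\dd\zeta_1$. The coefficient of $v^k$ in such an integral is a sum of algebraic integers divided by products $k_1\cdots k_j$ with $0<k_1<\dots<k_j=k$. Hence, for $a<A$ and $b<B$, the coefficients of $z^a\zeta^b$ up to $v^k$ become integral after multiplication by $q^B\delta_{k+B}$.

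Now let $J$ be one of the $J_i$, and let $u\in\cP(A,B)$ be a monomial. By \eqref{eq:horizontal} and the sentence following it, $H(u)$ is obtained in three steps:
\begin{enumerate}
\item form a fixed linear combination of $\partial t/t$ and of the $z^a\zeta^b$ multiplied by elements of $\cO$ or by the $g_Q$;
\item integrate once against $\omega$;
\item multiply by series $z^a\zeta^b$ and add.
\end{enumerate}
Each step introduces at most one factor $\delta_{k+O(1)}$ in the denominators. So there are integers $D_0,k_0\geqslant1$, depending on the $J_i$ but not on $k$, such that $D_0\delta_{k+k_0}^3$ is a common denominator of the coefficients of all the $H(u)$ up to $v^k$.

By \eqref{eq:JH}, an entry of $M_n(J)$ has the form $\Res(x^iy^jH(u)\omega)$ with $2i+3j\leqslant5n$. It becomes integral after multiplication by
\[
D=D_0\,q^{5n}\,\delta_{5n+k_0}^3 .
\]
The same description shows that, for every complex embedding of $L$, the series $x$, $y$, $\omega/\dd t$ and $H(u)$ converge on a punctured disc whose radius depends only on $E$ and $C$. Cauchy's formula then bounds the house of each entry by $O(c_0^n)$, where $c_0$ depends only on $E$ and $C$. We conclude by \eqref{eq:delta}, since $A+B\leqslant4m$ and $m\geqslant2$. \qed

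\section{The rank of the auxiliary matrix}\label{sec:rank}

We now prove Proposition~\ref{prop:rank}. Let $J$ be admissible with constant $\kappa\ne0$, and take $H$ and $S$ from Lemma~\ref{lem:system}. Suppose that the rows of $M_n(J)$ are dependent. Then some nonzero $R\in\cO_n\otimes\cP(\alpha,\beta)$ satisfies $J(RR')=0$ for all $R'\in\cO_{4n}\otimes\cP(\alpha,\beta)$. By \eqref{eq:JH} and Lemma~\ref{lem:duality}~\textbf{b)}, there is a linear map $P:\cP(\alpha,\beta)\to\cO_{n+1}$ such that
\begin{equation}\label{eq:pade}
H(Ru)-P(u)=O(t^{4n})\qquad\big(u\in\cP(\alpha,\beta)\big).
\end{equation}

\subsection{A space of functions stable under monodromy}

We extend scalars to $\C$. We have seen that the series $H(u)$ converge near $O$. On a small slit disc at $O$, put
\[
G(f)=H(f)-\kappa(p-1)\,\hat f\,\log t .
\]
Equation \eqref{eq:system} becomes
\begin{equation}\label{eq:G}
\partial G(f)-G(\partial f)=S(f).
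\end{equation}
This is a linear differential system for the $G(u)$, whose coefficients are elliptic functions with poles in $C$ only. Hence the $G(u)$ extend to the universal cover of $E(\C)\setminus C$. We extend $G$ and $P$ linearly over the meromorphic functions on this cover.

A deck transformation $\gamma$ adds to $(z,\zeta)$ a vector of periods. By Legendre's relation, the group $\Pi$ of these vectors is generated by a basis of $\C^2$. It is therefore Zariski dense in $\C^2$. We have $\gamma\varphi^\natural=(\varphi^\gamma)^\natural$, where $\varphi^\gamma$ is the translate of $\varphi$ by the corresponding vector.

Call a function-valued linear form $\eta$ \emph{horizontal} if $\partial\eta(f)=\eta(\partial f)$ for all $f$, or equivalently if all the $\eta(\varphi^\natural)$ are constant. The horizontal forms on $\cP(\alpha,\beta)$ make up a space of dimension $m$, on which deck transformations act unipotently. We define
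\[
\psi_\varphi=G(R\varphi^\natural)-P(\varphi^\natural)\qquad\big(\varphi\in\cP(\alpha,\beta)\big),
\]
\[
\cU_0=\{\eta(R):\eta\text{ horizontal on }\cP(\alpha,\beta)\},\qquad\cU=\cU_0+\{\psi_\varphi:\varphi\in\cP(\alpha,\beta)\}.
\]
Thus $\mu:=\dim_\C\cU\leqslant2m$.

\begin{lemma}\label{lem:monodromy}
\textbf{a)} Deck transformations preserve $\cU$ and act on it with determinant $1$.

\textbf{b)} The map $\varphi\mapsto\psi_\varphi$ is injective.
\end{lemma}

\begin{proof}
\textbf{a)} Since $S$ is single-valued, \eqref{eq:G} shows that $\eta_\gamma=\gamma G-G$ is horizontal on $\cP(A,B)$. We have
\[
\gamma\psi_\varphi=\psi_{\varphi^\gamma}+\eta_\gamma\big(R\,(\varphi^\gamma)^\natural\big).
\]
The last term lies in $\cU_0$, because $u\mapsto\eta_\gamma\big(u\,(\varphi^\gamma)^\natural\big)$ is horizontal on $\cP(\alpha,\beta)$. So $\cU$ is stable, and $\gamma$ acts unipotently on both $\cU_0$ and $\cU/\cU_0$.

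\textbf{b)} Let $\varphi\ne0$ and fix $Q\in C^*$. As $z_0$ runs through the points of $\C$ above $Q$, the vector
\[
(u_0,v_0)=\big(z_0,\ \zeta(z_0)-\zeta_Q\big)
\]
runs through a coset of $\Pi$. Here $\zeta(z_0)$ is the complex value, and $\zeta_Q\in K$ is viewed in $\C$. We can thus choose $z_0$ with $\varphi(u_0,v_0)\ne0$.

Let $\gamma$ be given by a small loop around $z_0$; it fixes $z$ and $\zeta$. For every $\chi\in\cP(A,B)$, the function $G(\chi^\natural)$ is a primitive of $S(\chi^\natural)$. The latter has at most a simple pole at $z_0$, with residue $\kappa\chi(u_0,v_0)$. Hence $\eta_\gamma(\chi^\natural)=2\pi i\kappa\,\chi(u_0,v_0)$. Since the $\chi^\natural$ span, this means that
\[
\eta_\gamma(f)=2\pi i\kappa\,f(z-u_0,\zeta-v_0)\qquad\text{for all }f.
\]
In particular,
\[
\gamma\psi_\varphi-\psi_\varphi=2\pi i\kappa\,\varphi(u_0,v_0)\,R(z-u_0,\zeta-v_0).
\]
The coefficients of $R$ are elliptic functions. If the last factor vanished identically, it would still vanish after adding any vector of $\Pi$ to $(u_0,v_0)$, and density would force $R=0$. Hence $\psi_\varphi\ne0$.
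\end{proof}

\subsection{Conclusion of the proof of Proposition~\ref{prop:rank}}

Let $W\ne0$ be the Wronskian, with respect to $\partial$, of a basis of $\cU$. By Lemma~\ref{lem:monodromy}~\textbf{a)}, it is a single-valued holomorphic function on $E(\C)\setminus C$. In each term of the determinant, the orders of derivation add up to $\mu(\mu-1)/2\leqslant2m^2$.

Near a point $z_0$ above $Q\in C^*$, every element of $\cU$ has the form $f_1+f_2\log(z-z_0)$ with $f_1,f_2$ holomorphic, because the $S(\chi^\natural)$ have at most simple poles there. So $W$ is meromorphic at $Q$, of order at least $-2m^2$.

Near $O$, every element of $\cU$ has the form $f_1+f_2\log z$, where $f_1,f_2$ have poles of order at most $n+2B$. Moreover, if $\varphi(0,0)=0$, then $\widehat{R\varphi^\natural}=0$, and so $\psi_\varphi=H(R\varphi^\natural)-P(\varphi^\natural)$. By \eqref{eq:pade}, this function vanishes to order at least $4n-B$. By Lemma~\ref{lem:monodromy}~\textbf{b)}, we may include $m-1$ such functions in our basis. So $W$ is meromorphic at $O$, of order at least
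\[
(m-1)(4n-B)-(m+1)(n+2B)-2m^2 .
\]

Thus $W$ is a nonzero elliptic function, and its divisor has degree zero. Adding the lower bounds at the $p$ points of $C$, we find
\[
(3m-5)\,n\leqslant(3m+1)B+2pm^2 .
\]
Since $m\geqslant2$, this contradicts the assumption on $n$. Proposition~\ref{prop:rank} is proved, and with it Theorem~\ref{th:main}. \qed

\section{Examples}\label{sec:examples}

\subsection{Particular regions}

\begin{itemize}
\item The choice $A=B=S$, $a_0=b_0=0$ gives Corollary~\ref{cor:main}~\textbf{a)}.

\item The choices $(A,B)=(S,1)$ and $(A,B)=(1,S)$, again with $a_0=b_0=0$, give Corollary~\ref{cor:main}~\textbf{b)}.

\item Take $A=B=S$ and $a_0=b_0=\lceil\varepsilon S\rceil$. For $S$ large, Theorem~\ref{th:main} gives $\dim_L\cV\geqslant c/(2\varepsilon)$. With $\varepsilon=c/(2r+2)$ we obtain Corollary~\ref{cor:main}~\textbf{c)}.

\item If all the $e_{-a,b}$ with $a\leqslant A$ and $b<B$ lie in a number field $L$, then $\dim_L\cV=1$. The field that they generate therefore has degree at least $c^2AB/\log(AB)$ over $\Q$, possibly infinite.
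\end{itemize}

\subsection{The lemniscatic curve}

Let $E$ be the curve $y^2=4x^3-4x$, and let $p\equiv1\pmod4$. Here $\Gamma=\varpi\Z[i]$ with $\varpi=2\int_0^1\dd x/\sqrt{1-x^4}$. The Hurwitz numbers $H_4=1/10$, $H_8=3/10,\dots$ are defined by
\[
\sum_{\gamma\in\Z[i]\setminus\{0\}}\gamma^{-k}=\frac{(2\varpi)^k}{k!}H_k ,
\]
so that $e_{k-1,0}=-2^kH_k/k$ when $4\mid k$. By Corollary~\ref{cor:main}~\textbf{b)}, the $p$-adic numbers
\[
\lim_{\nu\to\infty}H_{\nu!-k},\qquad 4\leqslant k\leqslant S,\quad 4\mid k,
\]
span a $\Q$-vector space of dimension $\gg\sqrt{S/\log S}$.

When both variables are allowed to move, Corollary~\ref{cor:main}~\textbf{a)} applies. Consider the normalized values of Katz's $p$-adic $L$-function of $\Q(i)$ at the nontrivial characters $(\alpha)\mapsto\alpha^{a}\overline\alpha^{\,b}$, with $0\leqslant a,b\leqslant S$ and $a\equiv b\pmod4$. Over any given number field, $\gg S/\sqrt{\log S}$ of them are linearly independent.

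\bigskip
\noindent\emph{Keywords}: $p$-adic $L$-functions, Eisenstein--Kronecker numbers, linear independence, Hankel matrices.

\noindent\emph{2020 Mathematics Subject Classification}. Primary 11J72; Secondary 11G15, 11G40, 11J61.

\end{document}
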